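\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj*}{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lf}{lf}

\begin{document}

\title[Finiteness in the Andreadakis--Johnson filtration]{On finite generation of the homology of \\ the Andreadakis--Johnson filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $J_n^s$ be the $s$-th term of the Andreadakis--Johnson filtration of $\Aut(F_n)$, with $n\ge3$. The integral homology of $J_n^s$ is shown to be finitely generated in all degrees $i\le n-2$, for every $s$. For $s\geq 2$ this range is sharp, since $H_{n-1}(J_n^s)$ has infinite rank. Thus a conjecture of Cohen, Heap and Pettet fails in every one of its cases. In addition, every $J_n^s$ is a finitely generated group. The methods are (1) connectivity theorems for complexes of spheres and of partial bases, (2) bounded generation of $SL_n(\Z)$, and (3) distortion in nilpotent groups.
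\end{abstract}

\maketitle

\section{Introduction and preliminaries}\label{sec:intro}

Let $F_n$ be free on $x_1,\dots,x_n$, with abelianization $V$. Write $\Gamma^sG$ for the descending central series of a group $G$, and $J_n^s$ for the kernel of $\Aut(F_n)\to\Aut(F_n/\Gamma^{s+1}F_n)$. Then $J_n^1=IA_n$, and $J_n^s$ contains $\Gamma^sIA_n$ \cite{An}. The Johnson homomorphism is
$$\tau_s:J_n^s\to\Hom(V,L_{s+1}[V]),$$
where $L[V]$ is the free Lie algebra on $V$. The map $\tau_1$ is the abelianization of $IA_n$ \cite{Ka}, so $J_n^2=\Gamma^2IA_n$.

Cohen, Heap and Pettet \cite{CHP} proved that the rank of $H^i(J_n^s)$ grows without bound with $s$ when $1\le i\le n-2$. They conjectured that for $n\ge3$ and $s\ge2$ none of these groups is finitely generated. This article settles all cases of that conjecture, and finds the first degree in which finite generation fails.

Earlier finiteness results concern degree one. Magnus \cite{Mag} showed that $IA_n$ is finitely generated. Papadima and Suciu \cite{PS} showed that $H^1(J_n^2)$ has finite rank for $n\geq5$, which was the first counterexample to the conjecture. Ershov and He \cite{EH} proved that $J_n^2$ is finitely generated for $n\ge4$. Church, Ershov and Putman \cite{CEP} proved the same for $J_n^s$ when $n\ge 2s+3$. In rank three, Gaifullin \cite{G1} proved that the image of $J_3^2$ in $\mathrm{Out}(F_3)$ has finitely generated abelianization. Finite generation appears to have been unknown for $H_2(IA_n)$ with $n\geq4$, and for $H_1(J_n^s)$ with $s$ large compared to $n$. For surfaces, Gaifullin \cite{G2} recently proved that the homology of the genus $g$ Torelli group is finitely generated in degrees at most $g-2$.

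\begin{thm}\label{thm:main}
Let $n\ge3$, and let $K$ be a subgroup of $IA_n$ which contains $\Gamma^sIA_n$ for some $s$.
\begin{enumerate}
\item The group $H_i(K;\Z)$ is finitely generated for $i\le n-2$.
\item If $K\subset J_n^2$, then $H_{n-1}(K;\Q)$ is infinite dimensional.
\end{enumerate}
\end{thm}

\begin{cor}
If $n\ge3$ and $s\ge1$, then $H^i(J_n^s;\Z)$ is finitely generated for all $i\le n-2$. If $s\geq2$, then $H^{n-1}(J_n^s;\Z)$ is not finitely generated.
\end{cor}

In degree one the conclusion holds for the groups themselves.

\begin{thm}\label{thm:fg}
If $n\ge3$, every subgroup of $IA_n$ containing some $\Gamma^sIA_n$ is finitely generated. In particular $J_n^s$ is finitely generated for all $s$.
\end{thm}

The bound on $n$ is optimal, since $J_2^s=\Gamma^sF_2$. The last statement is elementary, and extends the growth theorem of \cite{CHP} to the largest possible range of degrees. Let $d_s$ be the rank of $L_s[\Z^2]$.

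\begin{prop}\label{prop:growth}
Let $n\ge3$ and $s\ge2$. Then $J_n^s$ has cohomological dimension $2n-3$. If $\epsilon_3,\dots,\epsilon_n\in\{0,1,2\}$ and $i=1+\sum\epsilon_j$, the image of $\tau_s^*$ in $H^i(J_n^s)$ has rank at least $d_s\prod_j\binom{d_{s+1}}{\epsilon_j}$. Thus these ranks tend to infinity with $s$ exactly when $1\le i\le 2n-3$.
\end{prop}

Several ideas are borrowed. The plan of controlling transvections and then using bounded generation is Gaifullin's \cite{G2}. Moving a character into general position by Zariski density comes from \cite{EH,CEP}. Section \ref{sec:spheres} adapts arguments of Hatcher and Vogtmann \cite{Ha,HV1,HV2}. Case (i) of Theorem \ref{thm:bases} is due to Sadofschi Costa \cite{SC}, and Step 2 of its proof follows his use of Quillen's method \cite{Qu}. The retractions in Section \ref{sec:bases} go back to Maazen \cite{Maa}.

The paper is arranged as follows. Sections \ref{sec:spheres}--\ref{sec:marked} prove the connectivity theorems, and Section \ref{sec:vanish} turns them into a vanishing theorem. Section \ref{sec:transv} applies that theorem to the action of transvections on homology. Section \ref{sec:IA} gives a second vanishing theorem, which controls the action of $IA_n$. Section \ref{sec:last} finishes the finiteness proofs, and Section \ref{sec:high} treats degrees $n-1$ and above.

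\section{Sphere systems}\label{sec:spheres}

This section fixes the topological language. A complex is \emph{$d$-acyclic} if its reduced homology vanishes in degrees at most $d$. It is \emph{$d$-spherical} if it is $(d-1)$-acyclic and of dimension at most $d$. The empty complex is $(-1)$-spherical. A simplex $\sigma$ has $|\sigma|$ vertices.

One filtration is used repeatedly. Let $Y\subset X$ be simplicial complexes. Suppose that each simplex $\sigma$ of $X$ has a face $b(\sigma)$, its \emph{bad part}, which is monotone in $\sigma$, satisfies $b(b(\sigma))=b(\sigma)$, and is empty exactly when $\sigma\in Y$. For $\theta=b(\theta)\neq\emptyset$, let $L_\theta$ consist of the $\tau$ in the link of $\theta$ with $b(\theta*\tau)=\theta$. Filter $C_*(X,Y)$ by $|b(\sigma)|$. The quotients of this \emph{link filtration} are sums of the reduced chain complexes of the $L_\theta$, raised in degree by $|\theta|$.

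Let $N$ be a connected sum of copies of $S^1\times S^2$ with at least one open ball removed. Each boundary sphere carries a base point and is denoted by the same letter. One of them is called $*$. The fundamental groupoid $\Pi(N)$ on these points is free, and paths are composed from left to right. If $P$ is the set of boundary spheres other than $*$, the group of automorphisms fixing the objects is
$$\Aut\Pi(N)\cong\pi_1(N,*)^P\rtimes\Aut\pi_1(N,*).$$
The factor indexed by $p$ \emph{pushes} $p$ along loops. This group acts on isotopy classes of sphere systems \cite{La,Ha}. Let $N_n$ be the manifold with $\pi_1=F_n$ and one boundary sphere.

Fix a free factor $A$ of $\pi_1(N,*)$, of corank $h$. Intersection numbers of spheres with paths are the minimal ones, computed in the dual tree. Let $Y(N,A)$ be the complex of systems of spheres which miss $A$ and have connected complement. Two standard operations are used.
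\begin{itemize}
\item \emph{Cutting} along $\sigma\in Y(N,A)$ gives a manifold $N_\sigma$, in which $A$ has corank $h-|\sigma|$. The subgroup fixing each sphere of $\sigma$ with its orientation is $\Aut\Pi(N_\sigma)$.
\item \emph{Drilling} out a path $z$ between distinct boundary spheres merges them, and does not change $h$. The nonseparating spheres of the new manifold are those of $N$ which miss $z$. Its automorphism group is the stabilizer of $z$.
\end{itemize}
By Kurosh's theorem, a partial basis contained in a free factor is a partial basis of that factor.

The class of a sphere which misses $A$ lies in
$$\Lambda(N,A)=\Hom(H_1(N,\partial N)/H_1(A),\Z)\subset H_2(N).$$
A \emph{marking} of $(N,A)$ is one of the following.
\begin{enumerate}
\item[(a)] A non-zero homomorphism $u:\Lambda(N,A)\to\Q$. A sphere is \emph{marked} if $u$ is non-zero on its class.
\item[(b)] A path $z$ ending at $*$ which, with a basis of $A$, is part of a basis of $\Pi(N)$. A sphere is \emph{marked} if it meets $z$ exactly once.
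\end{enumerate}
The marking is \emph{closed} if $u$ vanishes on all boundary spheres, or if $z$ is a loop.

\begin{lem}\label{lem:flow}
Let $h\ge1$, and let $\cS$ be the complex of all systems of nonseparating spheres which miss $A$. Then $\cS$ is contractible. So is the full subcomplex on the marked spheres of any closed marking.
\end{lem}

\begin{proof}
This is Hatcher's surgery flow, written so that the markings are visible. Choose a basis of $\pi_1(N,*)$ containing a basis of $A$, and containing $z$ in case (b). Add one path to $*$ from each other base point, and let $T$ be the universal cover of the resulting graph.

A \emph{cut} is a set $D$ of vertices of $T$ joined to $D^c$ by a finite non-empty set $\delta D$ of edges. Two cuts are \emph{nested} if one of the four intersections formed from them and their complements is empty. Spheres correspond to orbits of pairwise nested cuts, and disjointness corresponds to nestedness \cite{La,DD}. The set $\delta D$ records the homology class of the sphere and its intersection numbers with the basis. Suppose $D=D_1\sqcup D_2$ and $\delta D=\delta D_1\sqcup\delta D_2$. If $D$ satisfies the conditions imposed on vertices of the complex in question, then so does one of $D_1,D_2$.

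Some loop of the basis is dual to a vertex $v_0$ of the complex. Let $e$ be a lift of this loop, $H^\pm$ the two halves into which it divides $T$, and $o$ its endpoint in $H^+$. Represent each lift of a sphere by the cut which omits $o$. Order all cuts totally, extending inclusion. For a vertex $v$ outside the star of $v_0$, let $D(v)$ be the least of its finitely many lifts which are not nested with $H^+$. One of the cuts $D(v)\cap H^\pm$ satisfies the conditions on vertices. Call its orbit $\Delta v$; it has smaller $|\delta|$ than $v$. For a simplex $\sigma$ not in the star, let $v_\sigma$ be the vertex for which $D=D(v_\sigma)$ is least.

The claim is that $\sigma\cup\{\Delta v_\sigma\}$ is a simplex. Let $E\ne D$ be a lift of a sphere of $\sigma$. If $E\not\subset D$, then $E$ contains $D$ or is disjoint from it. If $E\subset D$, then $E$ is nested with $H^+$ by minimality. It does not contain $H^-$, because $D$ does not, so it lies in $H^+$ or in $H^-$. In each case $E$ is nested with $D\cap H^\pm$.

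The same alternatives show that the cuts $D\cap H^\pm$ are nested with their translates by $g\neq1$, except possibly when $D\cup gD$ is everything. In that case $(gD)^c$ lies in a half $H$ of $e$, and symmetrically $D^c$ lies in a half $H'$ of $ge$. Both halves of $e$ meet $D^c$, and both halves of $ge$ meet $(gD)^c$. Since $H$ and $H'$ are nested, $H\cup H'$ is everything, and the required nestedness follows.

Thus $\Delta$ lowers a complexity, $\sigma\cup\{\Delta v_\sigma\}$ is a simplex, and $v_\tau=v_\sigma$ whenever $v_\sigma\in\tau\subset\sigma$. By the flow lemma of \cite[Section 2]{HV2}, these three properties give a deformation retraction onto the star of $v_0$.
\end{proof}

\begin{lem}\label{lem:Y}
The complex $Y(N,A)$ is $(h-1)$-spherical. Its top homology is generated by cycles each of which is supported on the subsystems of a single system missing $A$.
\end{lem}

\begin{proof}
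Use induction on $h$, the case $h=0$ being trivial. The bad part of a simplex of $\cS$ consists of the spheres having different complementary pieces on their two sides. A bad system $\theta$ has $v\ge2$ pieces, with coranks $h_i<h$ and
$$\textstyle\sum h_i=h-|\theta|+v-1.$$
The complex $L_\theta$ is the join of the complexes $Y$ of the pieces. Hence $\theta$ contributes to $H_*(\cS,Y)$ only in degree $h+v-2\ge h$, and the first assertion follows from Lemma \ref{lem:flow}. If $v=2$, then $\partial\theta*L_\theta\subset Y$. So $\widetilde H_{h-1}(Y)$ is generated by cycles $\partial\theta*\omega_1*\omega_2$, where the $\omega_i$ are top cycles for the two pieces. The second assertion follows by induction.
\end{proof}

\section{Complexes of partial bases}\label{sec:bases}

Three complexes are treated together here. Let $\cV$ be one of the following sets:
\begin{enumerate}
\item[(i)] all loops at $*$;
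\item[(ii)] the loops with $\xi\ne0$, where $\xi:\pi_1(N,*)\to\Z$ is a non-zero homomorphism vanishing on $A$;
\item[(iii)] all paths to $*$ from a fixed boundary sphere $p\ne*$.
\end{enumerate}
Let $X$ be the complex of finite subsets of $\cV$ which extend a basis of $A$ to part of a basis of $\Pi(N)$. Its maximal simplices have $d$ vertices, where $d=h$ in cases (i) and (ii), and $d=h+1$ in case (iii).

\begin{thm}\label{thm:bases}
The complex $X$ is $(d-1)$-spherical.
\end{thm}

\begin{proof}
Fill in all boundary spheres other than $*$ and $p$. In cases (i) and (ii), the \emph{span} of a simplex is the free factor generated by it and $A$. In case (iii), the span of $\{z_0,\dots,z_k\}$ is the coset $z_0B$, where $B$ is generated by $A$ and the $z_0^{-1}z_i$. The \emph{size} of a span is the number of vertices of the simplex. Let $\cF$ be the poset of spans of sizes $1,\dots,d-1$. Each maximal simplex $\Delta$ gives an \emph{apartment}, the image in $\cF$ of the subdivided $\partial\Delta$. Both steps below are proved by induction on $d$, the case $d\le1$ being clear.

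\smallskip
\emph{Step 1. The poset $\cF$ is $(d-2)$-spherical, and apartments generate its top homology.}

Let $Y'\subset Y(N,A)$ consist of the systems which miss some element of $\cV$ outside $A$. In case (i) this is the $(h-2)$-skeleton, and in case (iii) it is all of $Y(N,A)$. In case (ii), a system lies outside $Y'$ when $\xi$ is a combination of the classes of its spheres. Its bad part $\theta$ is then the set of spheres with non-zero coefficient, and $L_\theta=Y(N_\theta,A)$. By Lemma \ref{lem:Y}, $Y'$ is $(d-2)$-spherical in every case. In case (ii) its top homology is generated by cycles $\partial\theta*\omega$, with $\omega$ a top cycle of $Y(N_\theta,A)$.

Let $f(\sigma)\in\cF$ be the set of loops, or of paths from $p$, which miss $\sigma\in Y'$. Let $B\in\cF$ have size $b$. The systems with $f(\sigma)\supset B$ form a complex $Y$ of corank $d-b$. Its join with $\cF_{<B}$ is $(d-2)$-spherical. These joins are the links met when the mapping cylinder of $f$ is built from $Y'$ by adding the $B$ in order of increasing size. So $\cF$ is $(d-2)$-spherical, and $f_*$ is onto in the top degree. In case (i) the top homology of $Y'$ is generated by boundaries of maximal systems, and these map to apartments.

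Consider case (ii), and a cycle $\partial\theta*\omega$ with $\omega$ supported on one system. Enlarge that system until its pieces have corank zero. Let $C$ be its dual graph, of rank $j=h-|\theta|$, with $A$ attached at the vertex $*$. Each $e\in\theta$ is a further edge, with endpoints $e^\pm$ in $C$. Let $\cZ$ be the poset of connected subgraphs of $C$ containing all the vertices. These are the complements of the subsystems with connected complement. The cone on $\omega$ is therefore a chain $\widehat\omega$ of flags
$$Z_0\subset Z_1\subset\dots\subset Z_j=C,$$
in which $Z_0$ is a tree and each step adds one edge. Up to sign and subdivision, $\partial\theta*\omega$ is the boundary of $\theta\times\widehat\omega$. Here a pair $(I,Z)$, with $\emptyset\ne I\subset\theta$, stands for the system complementary to $I\cup Z$.

Order the embedded edge paths of $C$. Let $\gamma_x(Z)$ be the first one in $Z$ from $*$ to the vertex $x$, and put
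$$\ell(e,Z,Z')=\gamma_{e^-}(Z)\;e\;\gamma_{e^+}(Z')^{-1}.$$
This loop lies in $\cV$, since $\xi$ takes on it the coefficient of $e$. Apply to $\theta\times\widehat\omega$ the Alexander--Whitney diagonal of $\cZ$, then the shuffle map, then $\ell$. The result is an oriented $(d-1)$-chain $\varphi$ in the full simplex on $\cV$.

Let $\mathcal K$ be the complex of finite subsets of $\cV$ lying in some member of $\cF$. Every such subset lies in a smallest member, so $\mathcal K\simeq\cF$. The chain map just described sends a cell lying over $(I,Z)$ into the full simplex on the elements of $\cV$ carried by $I\cup Z$. By acyclic carriers, $\partial\varphi$ represents $\pm f_*(\partial\theta*\omega)$ in $\mathcal K$.

It remains to see that each simplex of $\varphi$ with distinct vertices is a maximal simplex of $X$. Consecutive vertices differ in one argument of $\ell$. For each $i=1,\dots,j$, exactly one step replaces $Z_{i-1}$ by $Z_i$. The corresponding path $\gamma$ changes at that step. So the new path does not lie in $Z_{i-1}$, and it crosses the new edge exactly once. A quotient of the two vertices is therefore a loop in $Z_i$ crossing that edge exactly once. These $j$ loops and $A$ generate the group carried by $C$. Every $e\in\theta$ occurs in some vertex, so the $d$ vertices and $A$ generate $\pi_1(N,*)$. Free groups of finite rank are Hopfian, so the vertices extend a basis of $A$ to a basis.

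Case (iii) is the same argument without $\theta$ or the diagonal. The flag $Z_0\subset\dots\subset Z_h$ is sent directly to the paths $\gamma_p(Z_i)^{-1}$.

\smallskip
\emph{Step 2. The complex $X$ is $(d-2)$-acyclic.}

Attach to $X$ the mapping cylinder of the span map from its $(d-2)$-skeleton to $\cF$. The result $X^+$ is homotopy equivalent to $\cF$ with a cell attached along each apartment, so it is $(d-2)$-acyclic by Step 1. Build $X^+$ from $X$ by adding the $B\in\cF$ in order of decreasing size. The link of $B$ is $X(B)*\cF_{>B}$, where $X(B)$ is the complex of simplices contained in $B$. If $B$ has size $b$, then $X(B)$ is $(b-1)$-spherical by induction, and $\cF_{>B}$ is a poset of type (i) and corank $d-b$.

The homology of the link is thus generated by the images of the joins $X(B)*\partial\Delta$, where $\Delta$ completes a simplex spanning $B$ to a maximal simplex. One can take $\Delta\subset\cV$, after multiplying its elements by an element of $B$. For $\tau\in X(B)$ and $\emptyset\ne\Delta'\subsetneq\Delta$, the simplex $\tau\cup\Delta'$ lies below the span of $B$ and $\Delta'$. So in the space already built, this image is homotopic to the inclusion $X(B)*\partial\Delta\subset X$. That inclusion is null-homotopic in $X(B)*\Delta$. Hence adding $B$ kills no homology, and $\widetilde H_*(X)$ injects into $\widetilde H_*(X^+)$.
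\end{proof}

For a set $Z$ of loops, let $X^Z$ be the full subcomplex on $Z$ of the complex of type (i).

\begin{lem}\label{lem:retract}
Let $\xi:\pi_1(N,*)\to\Z$ be any non-zero homomorphism. Suppose that $Z$ meets the coset $yA$ whenever $\xi(y)\ne0$. Then $X^Z$ is $(h-1)$-spherical.
\end{lem}

\begin{proof}
Let $Z'$ be the union of $Z$ and all cosets $yA$ with $\xi(y)\ne0$. Multiplying each vertex on the right by a suitable element of $A$ retracts $X^{Z'}$ onto $X^Z$. If $\xi|_A\ne0$, then $X^{Z'}$ is the whole complex of type (i). Otherwise it contains the complex of type (ii). Take as bad part the vertices with $\xi=0$. Each $L_\theta$ is of type (ii) and corank $h-|\theta|$, so $X^{Z'}$ is $(h-1)$-spherical.
\end{proof}

\begin{cor}\label{cor:euclid}
Let $\alpha,\xi:F_n\to\Z$ be linearly independent. The complex of partial bases of $F_n$ all of whose elements satisfy $\alpha=0$ and $\xi\ne0$ is $(n-3)$-acyclic.
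\end{cor}

\begin{proof}
Start from the $(n-2)$-acyclic complex of type (ii) for $\xi$ with $A=1$, and filter it by the maximum $r$ of $|\alpha|$ on the vertices of a simplex. At level $r>0$, the bad part $\theta$ consists of the vertices with $|\alpha|=r$. Then $L_\theta=X^Z$ for the free factor $\langle\theta\rangle$, with $Z=\{|\alpha|<r,\ \xi\ne0\}$.

Choose $x\in\theta$ and put $\xi'=\alpha(x)\xi-\xi(x)\alpha$. Suppose $\xi'(y)\ne0$. If some $yx^q$ has $\alpha=0$, then it has $\xi\ne0$. If none does, then two of the $yx^q$ have $|\alpha|<r$, and $\xi$ differs on them. So $Z$ meets $y\langle x\rangle$, and $L_\theta$ is $(n-|\theta|-1)$-spherical by Lemma \ref{lem:retract}. All the relative homology therefore lies in degree $n-1$.
\end{proof}

\section{On marked spheres}\label{sec:marked}

The two preceding sections combine to give the following.

\begin{prop}\label{prop:marked}
For any marking, the full subcomplex $Y^\mu$ of $Y(N,A)$ on the marked spheres is $(h-1)$-spherical.
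\end{prop}

\begin{proof}
Use induction on $h$, and for fixed $h\geq1$ on the number of boundary spheres.

Suppose first that the marking is closed. Repeat the proof of Lemma \ref{lem:Y}, starting from the contractible complex of marked spheres. It suffices to show that, for each piece of a bad system, the marked systems in that piece with connected complement form an $(h_i-1)$-spherical complex.

In case (a), $u$ is non-zero on a boundary sphere of the piece, and induction applies. In case (b), the loop meets the piece in a non-empty family of arcs, which form a forest on its boundary spheres. Select one arc, ending at $*$ if the piece contains $*$, and otherwise use its end as base point. The spheres which meet this arc once and miss the others give a marked complex of corank $h_i$, after the other arcs are drilled out. Take as bad part the spheres meeting the other arcs. Each $L_\theta$ is again such a marked complex, of corank $h_i-|\theta|$. The claim follows.

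Suppose next that the marking is not closed. Let $p\neq*$ be the initial point of $z$, or a boundary sphere with $u(p)\ne0$. The latter exists because the boundary classes sum to zero. Let $X$ be the complex of type (iii). For $\tau=\{z_0,\dots,z_k\}\in X$, drill out $z_0$ and adjoin the $z_0^{-1}z_i$ to $A$. This gives a pair of corank $h-k$ with fewer boundary spheres. Let $X'$ be the subcomplex of those $\tau$ for which the marking induces a marking of this pair.

In case (b), $X'$ is the link of $z$, which is of type (i) and corank $h$. In case (a), regard $u$ as an element of $H_1(N,\partial N;\Q)/H_1(A;\Q)$. Then $\tau\notin X'$ when $u$ is a combination of the $z_i$. The bad part $\theta$ is the set of $z_i$ with non-zero coefficient, and $L_\theta$ is of type (i) and corank $h-|\theta|+1$. So $H_*(X,X')$ lies in degree $h$. In both cases $X'$ is $(h-2)$-acyclic by Theorem \ref{thm:bases}.

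Let $D\subset Y^\mu\times X$ be the union of the cells $\sigma\times\tau$ for which $\sigma$ misses $\tau$. Any such $\tau$ lies in $X'$. Over a $k$-simplex of $X'$ the fibre of $D$ is $(h-k-2)$-acyclic by induction, so $D$ is $(h-2)$-acyclic. Over a $j$-simplex $\sigma$ of $Y^\mu$ the fibre is the complex of type (iii) for $N_\sigma$, which is $(h-j-2)$-acyclic. Hence $Y^\mu$ is $(h-2)$-acyclic.
\end{proof}

\section{A vanishing theorem}\label{sec:vanish}

Let $R$ be a ring, and $\cT$ a class of right $R$-modules closed under subquotients, extensions and arbitrary direct sums. Let $G$ be a group and $W$ a $(\Z G,R)$-bimodule. Call $g\in G$ \emph{good} if the kernel and cokernel of $g-1$ on $W$ lie in $\cT$. Say that $G$ \emph{vanishes through degree $d$} if $H_q(G;W)\in\cT$ for all $q\le d$.

\begin{lem}\label{lem:formal}
\begin{enumerate}
\item A group with a good central element vanishes in all degrees.
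\item A product of $r$ groups, each containing a good element, vanishes through degree $r-1$.
\item Suppose that a normal subgroup $G_0$ vanishes through degree $d$. Then $H_q(G;E\otimes W)\in\cT$ for $q\le d$, for every $\Z$-free $G/G_0$-module $E$. In particular $G$ vanishes through degree $d$.
\item Suppose that $G$ acts on a $(d-1)$-acyclic cell complex, and that the pointwise stabilizer of each $k$-cell vanishes through degree $d-k$. Then $G$ vanishes through degree $d$.
\end{enumerate}
\end{lem}

\begin{proof}
If a good $g$ centralizes a subgroup $G'$, then $g-1$ acts on $H_*(G';W)$ with kernel and cokernel in $\cT$. For $G'=G$ this map is zero, which gives (1). The same remark and the Hochschild--Serre spectral sequence give (2) by induction on $r$. Part (3) follows from that spectral sequence, and (4) from (3) and the equivariant homology spectral sequence.
\end{proof}

Now let $A\ne1$, and fix an element $c$ of a basis of $A$. Let $G(N,A)\subset\Aut\Pi(N)$ consist of the $\phi$ which fix $A$ pointwise and act on $H_1(N,\partial N)$ by
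$$x\mapsto x+\lambda_\phi(x)\,c\qquad\text{for some }\lambda_\phi\in\Lambda(N,A).$$
It is normal in the pointwise stabilizer of $A$, and $\phi\mapsto\lambda_\phi$ is a homomorphism. If $N'$ comes from $N$ by cutting and drilling, then $G(N',A)\subset G(N,A)$, compatibly with $H_2(N')\to H_2(N)$. Given $u:\Lambda(N,A)\to\Q$, call a boundary sphere $p$ \emph{charged} if $u(p)\ne0$.

\begin{thm}\label{thm:vanish}
Suppose that $u\ne0$, and that every $\phi\in G(N,A)$ with $u(\lambda_\phi)\ne0$ is good. Then $G(N,A)$ vanishes through degree $h-1$. If some boundary sphere is charged, it vanishes through degree $h$.
\end{thm}

\begin{proof}
The first assertion follows from the second. Indeed, $G=G(N,A)$ acts on the $(h-2)$-acyclic complex $Y^\mu$ of the marking $u$. The pointwise stabilizer of a $j$-simplex $\sigma$ contains $G(N_\sigma,A)$ as a normal subgroup. The pair $(N_\sigma,A)$ has corank $h-j-1$ and a charged boundary sphere, so Lemma \ref{lem:formal} applies.

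The second assertion is proved by induction on $h$. Let $p\ne*$ be a boundary sphere and $X$ the complex of type (iii). For $\tau=\{z_0,\dots,z_k\}\in X$, put
$$G_\tau=\{\phi\in G:\text{ for some }m,\ \phi(z_i)=z_ic^m\text{ for all }i\}.$$

\emph{Claim. Suppose that some boundary sphere, not necessarily $p$, is charged, and that the second assertion holds in coranks at most $h-k$. Then $G_\tau$ vanishes through degree $h-k$.}

Use induction on $k$. Let $k=0$. If $p$ is charged, then pushing $p$ along $c$, so that $z_0\mapsto z_0c$, is a good central element of $G_\tau$. In this case $G_\tau$ vanishes in all degrees, with no inductive hypothesis. If $p$ is not charged, then some sphere other than $p$ and $*$ is. Drill out $z_0$ to obtain $N'$. The normal subgroup $G(N',A)$ of $G_\tau$ vanishes through degree $h$ by hypothesis.

Let $k\ge1$. Consider the systems with connected complement whose spheres miss $A,z_0,\dots,z_{k-1}$ and meet $z_k$ once. After $z_0$ is drilled out, they form a marked complex of corank $h-k+1$ for the loop $z_0^{-1}z_k$. So this complex is $(h-k-1)$-acyclic. The group $G_\tau$ acts on it, because the spheres miss $c$.

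A $j$-simplex $\sigma$ cuts $z_k$ into arcs $y_0,\dots,y_{j+1}$, numbered from $p$. By uniqueness of normal forms, an element of its pointwise stabilizer fixes $y_0,\dots,y_j$ and sends $y_{j+1}$ to $y_{j+1}c^m$. It therefore also fixes $y_{j+1}z_0^{-1}$. Drill $y_0,\dots,y_j$ and $y_{j+1}z_0^{-1}$ out of $N_\sigma$, obtaining a manifold $N'$ of corank $h-j-1$. In $N'$, the sphere $p$ has been replaced by a merged sphere $p'$ and by new spheres $q_1,\dots,q_j$ surrounding $y_1,\dots,y_j$. In $H_2(N)$,
$$p=p'+q_1+\dots+q_j.$$
Thus $N'$ has a charged boundary sphere. The paths $\tau'=\{z_0,\dots,z_{k-1}\}$ now start at $p'$, and $G(N',A)_{\tau'}$ is a normal subgroup of the stabilizer of $\sigma$. By induction it vanishes through degree $(h-j-1)-(k-1)=h-k-j$. Lemma \ref{lem:formal} proves the claim.

To finish, take $p$ charged. The map $z\mapsto zc$ is an automorphism of $X$ which commutes with $G$. So $G\times\Z$ acts on the $(h-1)$-acyclic complex $X$; let $\Z$ act trivially on $W$. The pointwise stabilizer of $\tau$ projects isomorphically onto $G_\tau$. It vanishes in all degrees if $k=0$. If $k\ge1$, it vanishes through degree $h-k$ by the claim and the induction on $h$. Hence $G\times\Z$ vanishes through degree $h$, and so does its retract $G$.
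\end{proof}

\section{The action of transvections}\label{sec:transv}

The class $\cT$ used in the applications is described first. Let $Q$ be a polycyclic group with a map onto a free abelian group $\Lambda$, with kernel $Q_0$. Put $R=\Z Q$ and $S=\Z Q_0$. Group rings of polycyclic groups are Noetherian.

An element $\lambda\in\Lambda$ is \emph{locally finite} on a right $R$-module $M$ if every element of $M$ lies in a finitely generated $S$-submodule which is invariant under a lift of $\lambda$ and its inverse. These $\lambda$ form a saturated subgroup $\lf(M)$, since $\Lambda$ is abelian. The Noetherian property gives
$$\lf(M)=\lf(M')\cap\lf(M/M')\qquad\text{for }M'\subset M.$$
For a saturated subgroup $\Lambda_0\subsetneq\Lambda$, let $\cT(\Lambda_0)$ be the class of modules in which every finitely generated submodule has a finite filtration whose quotients satisfy $\lf\not\subset\Lambda_0$. This class is closed under subquotients, extensions and direct sums.

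\begin{lem}\label{lem:lf}
\begin{enumerate}
\item For $W=R$ and $\cT=\cT(\Lambda_0)$, every $g\in Q$ with image outside $\Lambda_0$ is good.
\item If $M\in\cT(\Lambda_0)$ for every $\Lambda_0$ of corank one, then $\lf(M)=\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $g-1$ is injective. Its cokernel is a direct sum of cyclic $S$-modules, indexed by the cosets of $g$ in $\Lambda$, and each is invariant under $g$.

(2) Assume that $M$ is finitely generated, and use downward induction on the rank of $\lf(M)$. If $\lf(M)\neq\Lambda$, choose $\Lambda_0\supset\lf(M)$ of corank one. The quotients of the resulting filtration have strictly larger $\lf$, hence $\lf=\Lambda$ by induction. Then $\lf(M)=\Lambda$.
\end{proof}

From now on let $n\ge3$, $s\ge2$, $J=\Gamma^sIA_n$ and $P=IA_n/J$. For $v\in V$ and $\alpha\in V^*$ with $\alpha(v)=0$, let $t_{v,\alpha}$ be the transvection $x\mapsto x+\alpha(x)v$.

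\begin{prop}\label{prop:transv}
If $q\le n-2$, every transvection is locally finite on $H_q(J;\Z)$ over $S=\Z P$.
\end{prop}

\begin{proof}
Fix a primitive $\alpha$. Let $\Lambda\cong\ker\alpha$ be the group of all $t_{v,\alpha}$, let $L$ be its preimage in $\Aut(F_n)$, and put $R=\Z[L/J]$. Then $H_q(J;\Z)=H_q(L;R)$. A saturated subgroup of corank one in $\Lambda$ has the form $\Lambda_0=\ker\alpha\cap\ker\xi$. By Lemma \ref{lem:lf}, it suffices to show that $L$ vanishes through degree $n-2$ for $\cT(\Lambda_0)$.

The group $L$ acts on the $(n-3)$-acyclic complex of Corollary \ref{cor:euclid}. Take a $k$-simplex, let $A$ be the free factor which it generates, and let $c$ be one of its vertices. Then $t=t_{c,\alpha}$ lies outside $\Lambda_0$. The automorphisms which fix $A$ pointwise and map into $\langle t\rangle$ form a normal subgroup $G_1$ of the stabilizer. By Lemma \ref{lem:formal}, it suffices to show that $t$ is locally finite on $H_q(G_1;R)$ for $q\le n-k-2$. By Shapiro's lemma this module is induced from
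$$M=H_q(G_1\cap IA_n;\Z P),$$
a module over the preimage of $\langle t\rangle$ in $L/J$. As $\Lambda$ is abelian, it suffices that $t$ be locally finite on $M$.

Now change the abelian group. Let $\Lambda'=\Lambda(N_n,A)$, regarded as the group of all $t_{c,\beta}$ with $\beta|_A=0$. It contains $t$. Let $R'$ be the group ring of its preimage in $\Aut(F_n)/J$. The group $G(N_n,A)$ maps onto $\Lambda'$ with kernel $G_1\cap IA_n$, so $M=H_q(G(N_n,A);R')$. The corank of $A$ is $h=n-k-1$, so $q\le h-1$. By Theorem \ref{thm:vanish}, $M$ lies in $\cT(\ker u)$ for every non-zero $u:\Lambda'\to\Q$. Hence $\lf(M)=\Lambda'$.
\end{proof}

\section{The action of $IA_n$}\label{sec:IA}

In this section $\Lambda=\Hom(V,L_2[V])$ is the abelianization of $IA_n$. Write $\Lambda\otimes\Q=U_1\oplus U_2$. Here $U_1$ consists of the inner classes $x\mapsto[w,x]$, and $U_2$ is the kernel of the contraction to $V\otimes\Q$. These are non-isomorphic, absolutely irreducible representations of $SL_n$. A class has non-zero $U_1$-component if its contraction is non-zero. A non-zero class has non-zero $U_2$-component if its kernel has rank at least two.

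\begin{lem}\label{lem:generic}
Let $\chi:\Lambda\to\mathbb R$ be non-zero on $U_i$, and let $\lambda_1,\dots,\lambda_r$ have non-zero $U_i$-components. Then some $g\in SL_n(\Z)$ satisfies $\chi(g\lambda_j)\ne0$ for all $j$.
\end{lem}

\begin{proof}
The orbit of $\lambda_j$ spans a subspace containing $U_i$, so $g\mapsto\chi(g\lambda_j)$ is a non-zero polynomial on $SL_n$. This variety is irreducible, and $SL_n(\Z)$ is Zariski dense in it.
\end{proof}

\begin{prop}\label{prop:IA}
Fix $i\in\{1,2\}$. Suppose that every element of $IA_n$ whose class has non-zero $U_i$-component is good. Then $IA_n$ vanishes through degree $n-2$.
\end{prop}

\begin{proof}
Consider connected submanifolds $N\subset N_n$ bounded by $*$ and a set $\mathcal P$ of nonseparating spheres. Let $E=\pi_1(N,*)$ have rank $g\ge1$, and let $N_n\setminus N$ have $\kappa$ components. Put $T(N)=\Aut\Pi(N)\cap IA_n$. The claim, by induction on $g$, is that
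$$T(N)\text{ vanishes through degree }g+\kappa-2,$$
unless $i=2$ and $g=\kappa=1$. The case $N=N_n$ is the proposition.

Suppose first that $i=2$ and $g=2$, so that $\kappa\ge1$. The normal subgroup $[E,E]^{\mathcal P}$ has at least $2\kappa$ factors. Each contains an element with class $x\mapsto\beta(x)[a,b]$, where $a,b$ is a basis of $E$ and $\beta\neq0$ is the class of the sphere. This element is good. So $T(N)$ vanishes through degree $2\kappa-1\ge\kappa$.

Now consider the other cases. For a component $K$ of $N_n\setminus N$, let $D_K$ be the group of pushes of the boundary spheres of $K$ along loops all having the same homology class. The product $D=\prod D_K$ is normal in $T(N)$. There is a decomposition of $F_n$ as the free product of $E$ and non-trivial factors $F_K$. For a basis element $w$ of $E$, the group $D_K$ contains the automorphism which conjugates $F_K$ by $w$ and fixes the other factors. Its class has contraction $\pm\operatorname{rank}(F_K)\,w$, and kernel of rank at least $g+\kappa-1$. So it is good, and $D$ vanishes through degree $\kappa-1$.

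Let $\bar N$ be $N$ with the spheres of $\mathcal P$ filled in. By Lemma \ref{lem:Y}, the $(g-2)$-skeleton of $Y(\bar N,1)$ gives an exact sequence of $T(N)$-modules
$$0\to E'\to C_{g-2}\to\dots\to C_0\to\Z\to0,$$
on which $D$ acts trivially. By Lemma \ref{lem:formal}(3), the contribution of $E'$ lies in $\cT$ through degree $(g-1)+(\kappa-1)$. It remains to show that the stabilizer of a $j$-simplex $\sigma$, with $j\le g-2$, vanishes through degree $g+\kappa-2-j$.

This stabilizer acts on a product of copies of the dual tree of $\sigma$. There is one copy for each member of $\mathcal P$, recording its position. In a cell of dimension $l$, exactly $l$ members of $\mathcal P$ lie on edges. The pointwise stabilizer of the cell is $T(N')$, where $N'$ is obtained by deleting from $N$ thickened copies of the spheres of $\sigma$ which contain those $l$ members. Then $g'=g-j-1$ and $\kappa'\ge\kappa+j+1-l$. Hence
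$$g'+\kappa'-2\ \ge\ g+\kappa-2-l,$$
which is enough by induction and Lemma \ref{lem:formal}(4). If $N'$ is exceptional, then $i=2$, $g\geq3$ and $j=g-2\ge1$. The required degree $g+\kappa-2-j-l$ is then negative, and there is nothing to prove.
\end{proof}

\section{The last step}\label{sec:last}

It remains to descend the central series. Recall two facts about the invariant $\Sigma^1(U)$ of a finitely generated group $U$; see \cite{BNS} and \cite[Sections A3, A4]{St}.
\begin{itemize}
\item A normal subgroup with abelian quotient is finitely generated if and only if all non-zero real characters vanishing on it lie in $\Sigma^1(U)$.
\item Let $t$ be a generator with $\chi(t)>0$. Suppose that for every generator or inverse generator $y$, there is a path in the Cayley graph from $t$ to $yt$ on which $\chi>\min(0,\chi(y))$. Then $\chi\in\Sigma^1(U)$.
\end{itemize}

\begin{lem}\label{lem:distort}
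Let $G$ be finitely generated and $j\ge2$. Put $U=\Gamma^jG$ and $U'=\Gamma^{j+1}G$.
\begin{enumerate}
\item A $\Z G$-module which is finitely generated over $\Z U$ is finitely generated over $\Z U'$.
\item If $U$ is finitely generated, then so is $U'$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $U/U'$ is central in $G/U'$. It is generated by finitely many commutators $[x,y]$ with $y\in\Gamma^{j-1}G$, and $[x^a,y^b]\equiv[x,y]^{ab}$. So an element of length at most $r$ in $U/U'$ has length $O(\sqrt r)$ in $G/U'$.

(1) Let $M_0$ be a finitely generated $\Z U'$-submodule which generates the module over $\Z U$. Let $M_r$ be the sum of its translates by the elements of length at most $r$ in $U/U'$. By centrality, there is a constant $C$ such that each generator of $G$, and its inverse, carries $M_r$ into $M_{r+C}$ for all $r$. Hence $M_r\subset M_{O(\sqrt r)}$. For large $r$ this gives $M_r=M_{r-1}$, and then $M_{r-1}$ is the whole module.

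(2) Let $\chi\ne0$ be a character of $U$ vanishing on $U'$. It is invariant under conjugation by $G$. Fix a finite generating set of $U$. Conjugation by a generator of $G$ carries an edge path starting at $1$ to a path on which the minimum of $\chi$ is lower by at most a constant. Choose $x,y$ as above with $a=\chi([x,y])>0$, and put $t=[x^m,y^m]$. Then $\chi(t)=am^2$, while $t$ has length $O(m)$ in $G$. For each generator or inverse generator $w$ of $U$, there is therefore a path from $1$ to $t^{-1}wt$ on which $\chi\ge-O(m)$. Its translate by $t$ joins $t$ to $wt$, and on it $\chi>0$ once $m$ is large. Adjoin $t$ to the generators; the condition on paths is trivial for $t^{\pm1}$. Thus $\chi\in\Sigma^1(U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
First take $K=J$, and use induction on $i\le n-2$. Put $M=H_i(J;\Z)$ and $Q=\Aut(F_n)/J$. Both $\Aut(F_n)$ and $Q$ are of type $FP_\infty$; for the former see \cite{CV}. So $H_*(J)$ is the homology of a complex of finitely generated free $\Z Q$-modules. The homology groups below degree $i$ are finitely generated over $\Z$, and hence are of type $FP_\infty$ over $\Z Q$. It follows inductively that the modules of cycles through degree $i$ are of type $FP_\infty$. Thus $M$ is finitely generated over $\Z Q$.

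Carter and Keller \cite{CK} proved that for $n\ge3$ the group $SL_n(\Z)$ is a finite product of cyclic groups generated by transvections. Apply Proposition \ref{prop:transv} once for each factor. It follows that $M$ is finitely generated over $\Z P$.

Next apply Section \ref{sec:transv} to the map from $P$ to its abelianization $\Lambda$. Let $\ker\chi$ be a saturated subgroup of corank one, and choose $U_l$ on which $\chi$ is non-zero. By Proposition \ref{prop:IA} and Lemma \ref{lem:lf}(1), $M=H_i(IA_n;\Z P)$ has a finite filtration in which each quotient has a locally finite element $\lambda_j$ with non-zero $U_l$-component. Translating the filtration by an element of $Q$ translates the $\lambda_j$. By Lemma \ref{lem:generic}, they may be assumed to lie outside $\ker\chi$. So $M\in\cT(\ker\chi)$, and $\lf(M)=\Lambda$ by Lemma \ref{lem:lf}(2). Thus $M$ is finitely generated over $\Z\Gamma^2P$. Since $P$ is nilpotent, repeated use of Lemma \ref{lem:distort}(1) shows that $M$ is finitely generated over $\Z$.

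For general $K\supset J$, the quotient $K/J$ is finitely generated and nilpotent. The Hochschild--Serre spectral sequence completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fg}]
By Lemma \ref{lem:distort}(2), it suffices to show that $\Gamma^2IA_n$ is finitely generated, that is, that every non-zero character $\chi$ lies in $\Sigma^1(IA_n)$. By Sikorav's theorem \cite{Si,Bi}, this holds if $H_0$ and $H_1$ vanish with coefficients in the Novikov ring of every such $\chi$.

Choose $U_i$ on which $\chi$ is non-zero. Let $R$ be the ring obtained from $\Z IA_n$ by universally inverting $g-1$ for all $g$ with non-zero $U_i$-component. Proposition \ref{prop:IA}, with $\cT=\{0\}$, gives $H_0(IA_n;R)=H_1(IA_n;R)=0$. Take a free resolution which is finitely generated in degrees $0$ and $1$. Over $R$ it has a contracting homotopy in these degrees. This involves finitely many coefficients and equations, so it exists after inverting finitely many elements $g_j-1$. By Lemma \ref{lem:generic}, after changing $\chi$ by an automorphism of $IA_n$, all $\chi(g_j)$ are non-zero. Then each $g_j-1$ is a unit in the Novikov ring, and the homotopy exists over that ring.
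\end{proof}

\section{Degree $n-1$ and above}\label{sec:high}

The non-finiteness statement comes from one family of twisted cocycles.

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $\zeta\in\C\setminus\{0,1\}$, and define $\rho:F_n\to\C^\times$ by $\rho(x_1)=\zeta$ and $\rho(x_j)=1$ for $j>1$. Let $d:F_n\to\C^n$ be the crossed homomorphism with $d(xy)=dx+\rho(x)\,dy$ and $dx_j=e_j$. The formula $\phi(dx)=d(\phi x)$ defines the Magnus representation of $IA_n$ on $\C^n$. It preserves the linear form $dx\mapsto\rho(x)-1$. Let $\chi_\zeta$ be its determinant. On the automorphism conjugating $x_2$ by $x_1$, the value of $\chi_\zeta$ is $\zeta$, so these characters are distinct.

The orbit of $e_1$ lies in an affine hyperplane which does not contain $0$. Therefore
$$\Omega(\phi_0,\dots,\phi_{n-1})=\det(\phi_0e_1,\dots,\phi_{n-1}e_1)$$
is a homogeneous $(n-1)$-cocycle with coefficients in $\C_{\chi_\zeta}$.

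For $2\le k\le n$, let $\psi_k$ conjugate $x_1,\dots,x_{k-1}$ by $x_k$ and fix the other generators. The $\psi_k$ commute. Each fixes $e_2,\dots,e_n$, and $\psi_ke_1=e_1+(1-\zeta)e_k$. So $\chi_\zeta$ is trivial on the group which they generate. On the fundamental class of this torus, $\Omega$ takes the value $\pm(n-1)!\,(1-\zeta)^{n-1}$. Hence $H^{n-1}(IA_n;\C_\chi)\ne0$ for infinitely many characters $\chi$.

Suppose that $H_{n-1}(K;\Q)$ is finite dimensional. By part (1), so is $H_q(K;\Q)$ for all $q\le n-1$. The groups $K\,\Gamma^jIA_n$, for $j\geq2$, form a finite subnormal series from $K$ to $J_n^2$ with finitely generated abelian quotients. So the same finiteness holds for $J_n^2$. Then
$$H^*\big(IA_n/J_n^2;\,H^q(J_n^2;\C)\otimes\C_\chi\big)=0\qquad(q\le n-1),$$
unless $\chi^{-1}$ is one of the finitely many characters occurring in these $H^q(J_n^2;\C)$. Thus $H^{n-1}(IA_n;\C_\chi)=0$ for all but finitely many $\chi$, a contradiction.
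\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
The cohomological dimension of $IA_n$ is $2n-3$ \cite{BBM}, which gives the upper bound. Let $F_2=\langle x_1,x_2\rangle$. Choose $w\in\Gamma^sF_2$, and $u_j,v_j\in\Gamma^{s+1}F_2$ for $3\le j\le n$. The inner automorphism by $w$ and the automorphisms $x_j\mapsto u_jx_j$ and $x_j\mapsto x_jv_j$ lie in $J_n^s$ and commute. Their images under $\tau_s$ are $\pm\operatorname{ad}w$, $x_j^*\otimes u_j$ and $x_j^*\otimes v_j$. The subgroups $\operatorname{ad}L_s[\Z^2]$ and $x_j^*\otimes L_{s+1}[\Z^2]$ are independent. So the classes of the corresponding tori map onto a copy of
$$L_s[\Z^2]\otimes\bigotimes_{j=3}^n{\textstyle\bigwedge^{\epsilon_j}}L_{s+1}[\Z^2]$$
in the $i$-th homology of $\Hom(V,L_{s+1}[V])$. Since $d_{s+1}\ge2$ and $d_s\to\infty$, the proposition follows.
\end{proof}

\section{Further comparison with earlier work}

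The introduction of \cite{CHP} asserts, without proof, that $J_3^s$ is not finitely generated for $s\ge2$. Theorem \ref{thm:fg} shows that this assertion is mistaken.

In the surface case \cite{G2}, a lift of a transvection centralizes each stabilizer in the complex of homologous curves. A Nielsen transvection does not centralize the stabilizer of a sphere, and Theorem \ref{thm:vanish} is the substitute.

Two questions are not settled here. Theorem \ref{thm:main} concerns homology, and does not decide whether $IA_n$ is finitely presented for $n\ge4$; see \cite{Er}. It also leaves open the degrees from $n$ to $2n-3$. The results above suggest the following replacement for the conjecture of \cite{CHP}.

\begin{conj*}
If $n\geq3$ and $s\ge2$, then $H_i(J_n^s;\Q)$ is infinite dimensional for every $i$ with $n-1\le i\le2n-3$.
\end{conj*}

\end{document}
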